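\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Hy}{\mathcal{H}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ep}{\epsilon}
\newcommand{\nat}{\mathbin{\natural}}

\begin{document}
\title[Anti-self-dual orbifold-cone metrics]{An existence theorem for anti-self-dual\\ orbifold-cone metrics}
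\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Taubes proved that a closed oriented four-manifold admits an anti-self-dual metric after sufficiently many blow-ups. We prove an analogue for metrics with cone singularities, in which the four-manifold is not changed. Every embedded surface in every closed oriented four-manifold becomes, after connected sum with sufficiently many unknotted projective planes, the singular set of an unobstructed anti-self-dual metric with cone angle $\pi$. If the projective planes are added as separate components, the same holds for every cone angle $2\pi/p$, $p\geq2$. As applications, we answer an existence question of Lock and Viaclovsky on $S^4$, and show that every closed oriented four-manifold is the quotient of an anti-self-dual manifold by an isometric involution with connected fixed set.
\end{abstract}
\maketitle

\section{Introduction}

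We study the existence problem for anti-self-dual metrics of the following kind. Throughout, $M$ is a closed, connected, oriented smooth four-manifold. A \emph{surface} $\Sigma\subset M$ is closed and smoothly embedded, but may be disconnected or non-orientable.

\begin{definition}\label{def}
Let $p\geq 2$ be an integer. An \emph{orbifold-cone metric} on $(M,\Sigma)$ with cone angle $2\pi/p$ is a smooth orbifold metric with singular set $\Sigma$, whose local groups along $\Sigma$ are generated by $(z_1,z_2)\mapsto(z_1,e^{2\pi i/p}z_2)$.
\end{definition}

Such a metric is \emph{anti-self-dual} if $W^+\equiv0$, and \emph{self-dual} if $W^-\equiv 0$. Reversing orientation exchanges the two conditions. Deformations of an anti-self-dual metric are governed by the elliptic complex
\begin{equation}\label{complex}
\Gamma(TM)\overset{\K}{\longrightarrow}\Gamma(S^2_0T^*M)\overset{\D}{\longrightarrow}\Gamma(S^2_0\Lambda^2_+),
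\end{equation}
where $\K\xi$ is the trace-free part of the Lie derivative of $g$ along $\xi$, and $\D$ is the linearization of $W^+$. The metric is \emph{unobstructed} if $\D$ is onto.

There are topological restrictions on the pair $(M,\Sigma)$. The signature formula of Atiyah--LeBrun \cite{AL} gives $3\tau(M)\leq(1-p^{-2})[\Sigma]^2$. Lock--Viaclovsky \cite{LV} showed that the index of \eqref{complex} is
\begin{equation}\label{index}
\tfrac12\big(15\chi(M)+29\tau(M)\big)-4\chi(\Sigma)-4[\Sigma]^2,
\end{equation}
and deduced that many surfaces in $S^4$ are not singular sets of unobstructed metrics. The examples discussed in these two papers are very special. For smooth metrics, by contrast, there is a general existence theorem.

\begin{theorem}[Taubes \cite{Taubes}]
For every $M$ and all sufficiently large $N$, the manifold $M\#N\CPb$ admits an anti-self-dual metric.
\end{theorem}

We will show that in the orbifold-cone setting it is enough to stabilize the surface. Let $\RP^2_\pm\subset S^4$ be the two Veronese surfaces, with self-intersection $\pm2$. Write $\Sigma\#N\RP^2_+\subset M$ for the connected sum of the pair $(M,\Sigma)$ with $N$ copies of $(S^4,\RP^2_+)$, all attached to one chosen component of $\Sigma$. This surface agrees with $\Sigma$ outside a ball. Our main result is the following.

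\begin{theorem}\label{main}
Let $\Sigma\subset M$ be any non-empty surface. For all sufficiently large $N$, the pair $(M,\Sigma\#N\RP^2_+)$ admits an unobstructed anti-self-dual orbifold-cone metric with cone angle $\pi$.
\end{theorem}

For the other cone angles we prove a version in which the projective planes are separate components. Write $\Sigma\sqcup N\RP^2_+$ for the union of $\Sigma$ with $N$ copies of $\RP^2_+$ lying in disjoint balls of $M\setminus\Sigma$.

\begin{theorem}\label{split}
Let $\Sigma\subset M$ be any surface, possibly empty, and let $p\geq2$. For all sufficiently large $N$, the pair $(M,\Sigma\sqcup N\RP^2_+)$ admits an unobstructed anti-self-dual orbifold-cone metric with cone angle $2\pi/p$.
\end{theorem}

\begin{remark}
We do not know whether Theorem \ref{main} holds for $p\geq3$, since the construction in Section \ref{chains} uses reflections. We also do not estimate $N$.
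\end{remark}

\subsection{Metrics on arbitrary four-manifolds}
The first consequence is that the ambient manifold is subject to no restriction.

\begin{corollary}\label{c1}
Every $M$ admits unobstructed anti-self-dual orbifold-cone metrics of cone angle $2\pi/p$ for each $p\geq2$. For $p=2$, the singular set can be taken to be a connected surface contained in a ball.
\end{corollary}

This applies, for instance, to $\CP^2$ and to $S^2\times S^2$, which have no smooth anti-self-dual metrics.

\subsection{Self-dual metrics on $S^4$}
Let $\Sigma^j\subset S^4$ be diffeomorphic to the connected sum of $j$ projective planes. Its self-intersection has the form $-2j+4m$ with $0\leq m\leq j$. Lock--Viaclovsky proved that an unobstructed self-dual orbifold-cone metric on $(S^4,\Sigma^j)$ forces $m<j/4$, and they posed the problem of finding examples with $j>1$ \cite[Section 1.1]{LV}. We obtain examples for every $j$, and realize a fixed fraction of the allowed self-intersections.

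\begin{corollary}\label{c2}
Unobstructed self-dual orbifold-cone metrics on $S^4$ exist with the following singular sets.
\begin{enumerate}
\item A surface $\Sigma^j$ with $[\Sigma^j]^2=-2j$, for every $j\geq1$ and every cone angle $2\pi/p$.
\item A surface $\Sigma^j$ with $[\Sigma^j]^2=-2j+4m$ and cone angle $\pi$, whenever $j\geq1$ and $0\leq m\leq j/j_0$. Here $j_0$ is a universal constant.
\item The surface $\Sigma\#N\RP^2_-$ with cone angle $\pi$, for any connected surface $\Sigma$, knotted or not, and all large $N$.
\end{enumerate}
\end{corollary}

\subsection{Involutions}
The double cover of $S^4$ branched along $\RP^2_+$ is $\CPb$, and the covering involution is complex conjugation $c$ \cite{Kuiper,Massey}. So Theorem \ref{main} gives an equivariant form of Taubes's theorem, in which every blow-up is made at a fixed point.

\begin{corollary}\label{c3}
Let $\iota$ be a smooth orientation-preserving involution of a closed, connected, oriented four-manifold $\tilde M$, whose fixed set is a non-empty surface. For all large $N$, the equivariant connected sum $(\tilde M,\iota)\#N(\CPb,c)$ admits an invariant anti-self-dual metric. Moreover, every $M$ is the quotient of a smooth anti-self-dual manifold by an isometric involution with connected fixed set.
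\end{corollary}

\subsection{The method and earlier work}
Theorem \ref{split} uses Taubes's idea of cancelling $W^+$ by many small connected summands, with Hitchin's Einstein orbifolds \cite{Hitchin} in place of $\CPb$. We give a complete proof, which does not rely on \cite{Taubes}. The analysis on long necks follows Floer \cite{Floer} and Kovalev--Singer \cite{KS}. The latter treat isolated orbifold points, and also extend Taubes's theorem to manifolds with cylindrical ends.

The summands have to be placed throughout $M$, so this method leaves many new components in the singular set. The main new ingredient is a surgery along arcs which joins these components without changing $M$. We replace a thin neighborhood of an arc by a quotient of $\Hy\times S^2$. This creates a chain of singular spheres, each crossing the next, and we resolve the crossings with Eguchi--Hanson metrics. Chains of balls and their reflection groups were used in conformally flat geometry by Gromov--Lawson--Thurston \cite{GLT} and Kapovich \cite{Kapovich}. Resolution by Eguchi--Hanson metrics in anti-self-dual gluing goes back to LeBrun--Singer \cite{LS}.

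The paper is organized as follows. Section \ref{setup} contains the gluing analysis, and Theorem \ref{split} is proved in Section \ref{cancel}. The surgery along arcs is carried out in Section \ref{chains}. Theorem \ref{main} is proved in Section \ref{join}, and the corollaries in Section \ref{coro}.

\section{Analysis of the operator $\D$}\label{setup}

All orbifolds are oriented and four-dimensional. Besides the local groups of Definition \ref{def}, we allow $\Gamma_0=\{\pm1,\pm c\}$ acting on $\CC^2$, where $c$ is complex conjugation. A point with this group is called a \emph{node}. Two sheets of cone angle $\pi$ cross there. We write $g_E$ for the Euclidean metric, $\|\cdot\|$ for the $L^2$ norm, and $\|\cdot\|_k$ for the Sobolev $L^2_k$ norm. A family of metrics has \emph{bounded geometry} if balls of a fixed radius have uniformizing charts, with groups of bounded order, in which the metric and its inverse are uniformly bounded with all derivatives.

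Let $g$ be any metric. For a trace-free symmetric endomorphism $h$, put $g^h=g(e^h\cdot,\cdot)$. We identify the bundles of $g^h$ with those of $g$ by the isometry $e^{h/2}$. Let $\F_g(h)\in\Gamma(S^2_0\Lambda^2_+)$ be the self-dual Weyl operator of $g^h$, and write
\[
\F_g(h)=W^+(g)+\D h+\cN(h),
\]
where $\D$ is the linearization at $h=0$. Conformal invariance reads
\begin{equation}\label{conf}
\F_{\rho^{-2}g}=\rho^2\F_g .
\end{equation}
In bounded geometry, for $h,h'$ small in $L^2_5$,
\begin{equation}\label{quad}
\|\cN(h)-\cN(h')\|_3\leq C(\|h\|_5+\|h'\|_5)\|h-h'\|_5 .
\end{equation}

In flat space, $(\D^*U)_{ij}$ is a non-zero multiple of $\partial_k\partial_lU_{ikjl}$, where $U$ is viewed as an algebraic Weyl tensor. For anti-self-dual Ricci-flat metrics, Itoh's formula \cite{Itoh} gives
\begin{equation}\label{itoh}
\D\D^*=c_0(\nabla^*\nabla)^2,\qquad c_0>0 .
\end{equation}
For a general metric the two sides differ by curvature terms of order at most two in $U$. So if $\kappa$ bounds the curvature and its first two derivatives, and $U$ has compact support, then
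\begin{equation}\label{ibp}
\big|\,\|\D^*U\|^2-c_0\|\nabla^2U\|^2\big|\leq C\kappa(1+\kappa)\|U\|\,\|U\|_2 .
\end{equation}
In particular, with $C$ depending only on $\kappa$,
\begin{equation}\label{garding}
\|U\|_2\leq C(\|\D^*U\|+\|U\|).
\end{equation}

\begin{definition}
A metric is \emph{$C$-coercive} if $\|U\|\leq C\|\D^*U\|$ for all compactly supported $U$.
\end{definition}

By \eqref{conf}, the metric $\rho^{-2}g$ is $C$-coercive exactly when $\|U\|\leq C\|\rho^2\D^*U\|$, with the operator and the norms taken with respect to $g$.

\begin{lemma}\label{ift}
In a family of $C_0$-coercive compact orbifolds of bounded geometry, every member with $\|W^+\|_3$ sufficiently small admits an unobstructed anti-self-dual metric.
\end{lemma}

\begin{proof}
By coercivity and elliptic estimates, $\cL=\D\D^*:L^2_7\to L^2_3$ has a uniformly bounded inverse. By \eqref{quad} and the contraction principle, the equation $\cL u=-W^+-\cN(\D^*u)$ has a solution with $\|u\|_7\leq C\|W^+\|_3$. Then $\F(\D^*u)=0$. This is a quasilinear elliptic system for $u\in C^{4,\alpha}$, so $u$ is smooth. The new metric is $C^2$-close to the old one, so it is coercive by \eqref{garding}.
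\end{proof}

\begin{lemma}\label{patch}
Let $g$ have bounded geometry, and let $\chi_1^2+\chi_2^2+\chi_3^2=1$ with $|\nabla\chi_i|+|\nabla^2\chi_i|\leq\vartheta$. Suppose that near the support of $\chi_i$, the metric $g$ is $\vartheta$-close in $C^2$ to the restriction of a $C_0$-coercive metric $g_i$. If $\vartheta$ is small enough, then $g$ is $C$-coercive, where $C$ and the threshold for $\vartheta$ depend only on $C_0$ and the geometry bounds.

The same holds if a term $\|\Psi^*U\|$ is added to the right side of the estimates for $g_1$ and for $g$, where $\Psi^*$ is uniformly bounded on $L^2$ and depends only on the restriction of $U$ to $\{\chi_1=1\}$.
\end{lemma}

\begin{proof}
We have $\|\D_{g_i}^*(\chi_iU)-\chi_i\D_g^*U\|\leq C\vartheta\|U\|_2$. Apply the estimate for $g_i$ to $\chi_iU$, sum over $i$, and absorb the error using \eqref{garding}.
\end{proof}

We will remove points and arcs from our orbifolds. In $\RR^4=\RR\times\RR^3$, write $x=(x_0,x')$. Let $G_L$ be the group generated by the two half-turns
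\[
x\mapsto(-x_0,x_1,x_2,-x_3),\qquad x\mapsto(2L-x_0,x_1,x_2,-x_3).
\]
A \emph{straight arc} in a Riemannian orbifold is the image of the axis $\{x'=0\}$ in an open set identified with $(\RR\times B^3)/G_L$, in such a way that $g=g_E$ along the axis. Here $B^3$ is a small ball. The arc runs from the singular set to the singular set.

\begin{lemma}\label{puncture}
Let $A$ be a finite set or a straight arc in a compact Riemannian orbifold $(X,g)$. Use normal coordinates at the points of $A$ in the first case. Let $\rho>0$ be smooth on $X\setminus A$ and equal to the Euclidean distance to $A$ near $A$.
\begin{enumerate}
\item For each $h\in L^2_2$ there is a smooth vector field $\xi$ on $X\setminus A$, supported in a prescribed neighborhood of $A$, such that
\[
\|\rho^{-2}(h-\K\xi)\|\leq C\|h\|_2 .
\]
\item If $g$ is anti-self-dual and unobstructed, then $\rho^{-2}g$ is coercive on $X\setminus A$.
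\end{enumerate}
\end{lemma}

\begin{proof}
Since $A$ has codimension at least three, Hardy's inequality gives $\|h/\rho\|+\|\nabla h/\rho\|\leq C\|h\|_2$. Near $A$, define
\[
\bar h(x)=\int h(x+\rho(x)y)\,\varphi(y)\,dy,
\]
where $\varphi$ is a radial bump function of integral one supported in $|y|\leq\frac12$. For such $y$ and $0\leq s\leq1$, the maps $x\mapsto x+s\rho(x)y$ are uniformly bi-Lipschitz and change $\rho$ by a bounded factor. Hence, near $A$,
\[
\|\rho^{-2}(h-\bar h)\|+\|\nabla\bar h/\rho\|+\|\bar h/\rho\|\leq C\|h\|_2 .
\]
Near a point, put $\xi=\frac12\bar h\,x$. Near the axis, put
\[
\xi^0=\sum_{j\geq1}\bar h_{0j}x_j,\qquad
\xi^i=\tfrac12\sum_{j\geq1}(\bar h_{ij}-\bar h_{00}\delta_{ij})x_j\quad(i\geq1).
\]
These formulas are equivariant, so $\xi$ descends to the orbifold. Because $g-g_E=O(\rho)$, the Lie derivative of $g$ along $\xi$ equals $\bar h$, up to a multiple of $g$ and an error $O(\rho|\nabla\bar h|+\rho|\bar h|)$. Take trace-free parts, and cut off $\xi$ at a fixed distance from $A$. This proves (1).

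For (2), let $U$ have compact support in $X\setminus A$, and write $U=\D h$ with $\|h\|_2\leq C\|U\|$. Since $\D\K=0$,
\[
\|U\|^2=\langle\D^*U,h-\K\xi\rangle\leq C\|\rho^2\D^*U\|\,\|U\|. \qedhere
\]
\end{proof}

These lemmas give the orbifold version of the connected sum theorem of Donaldson--Friedman \cite{DF} and Floer \cite{Floer}.

\begin{proposition}\label{sum}
Let $X_1,X_2$ be compact unobstructed anti-self-dual orbifolds. Suppose the local group actions at $q_1\in X_1$ and $q_2\in X_2$ are identified by an orientation-reversing linear isometry. Then the corresponding connected sum admits an unobstructed anti-self-dual metric.
\end{proposition}

\begin{proof}
Cut off $g_i$ in normal coordinates, so that it is Euclidean for $|x|\leq\mu$ and unchanged for $|x|\geq2\mu$. This changes $\rho^{-2}g_i$ by $O(\mu^2)$ with all derivatives, and makes its end an exact cylinder. Truncate the cylinders at $|x|=\mu^2$ and join them. The result has $\|W^+\|_3=O(\mu^2)$. It is uniformly coercive by Lemmas \ref{puncture} and \ref{patch}, with $\vartheta=O(1/|\log\mu|)$. Now apply Lemma \ref{ift}.
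\end{proof}

From now on, $\#$ between orbifolds denotes connected sum at smooth points, and $\natural$ denotes connected sum at singular points other than nodes.

\section{Cancelling the self-dual Weyl curvature}\label{cancel}

Fix $p\geq2$, and let $P_p$ be the orbifold $(S^4,\RP^2_+)$ with cone angle $2\pi/p$. Hitchin \cite{Hitchin} constructed an anti-self-dual Einstein metric of positive scalar curvature on $P_p$. Any such metric is unobstructed \cite{Itoh}, \cite[Section 5]{LV}. It is not locally conformally flat, since its signature integral equals $-\frac23(1-p^{-2})\neq0$ by \cite{AL}. We must construct an unobstructed anti-self-dual metric on $(M,\Sigma)\#NP_p$. By Proposition \ref{sum}, it is enough to do so for one value of $N$.

\subsection{The asymptotics of Hitchin's metric}
Let $E=S^2_0\Lambda^2_+\RR^4$. For $w\in E$, put
\[
(k_w)_{ij}=-\tfrac13\,w_{ikjl}\frac{y_ky_l}{|y|^4}=\tfrac16\,w_{ikjl}\,\partial_k\partial_l\log|y| .
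\]
Thus $k_w$ is a non-zero multiple of $\D^*(w\log|y|)$. By \eqref{itoh}, the distribution $\D k_w$ is a non-zero multiple of $w\delta_0$. Fix a radial cutoff $\chi$, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq\frac32$. Let $\psi_w$ be the restriction of $\D(\chi k_w)$ to $\RR^4\setminus\{0\}$. It is even, and is supported in $1\leq|y|\leq\frac32$. The distribution $\D(\chi k_w)$ has integral zero, so
\begin{equation}\label{moment}
\int\psi_w=c_1w,\qquad c_1\neq0 .
\end{equation}

Choose a smooth point $q\in P_p$ at which $W^-\neq0$. Make a conformal change so that the Ricci tensor vanishes at $q$, take normal coordinates $x$, and invert by $y=x/|x|^2$. The inversion reverses orientation. We obtain an anti-self-dual metric on $P_p\setminus\{q\}$ which near infinity is
\[
g_E+k_w+O(|y|^{-3}),\qquad 0\neq w\in E,
\]
with corresponding estimates on derivatives.

Let $w_1,\dots,w_{60}$ be the images of $w$ under the icosahedral subgroup of $SO(\Lambda^2_+)$. This group acts irreducibly on $E$. Hence $\sum w_a=0$, and $\sum\langle v,w_a\rangle w_a=c_2v$ for all $v \in E$, with $c_2>0$. Setting $\tau_a(v)=1+c_2^{-1}\langle v,w_a\rangle$, we have
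\begin{equation}\label{balance}
\sum_a\tau_a(v)\,w_a=v .
\end{equation}
Fix $v_0>0$ so that $\frac12\leq\tau_a(v)\leq2$ for $|v|\leq v_0$. Rotating, rescaling, and pulling back by diffeomorphisms, we obtain metrics $g_{a,\tau}$ on $P_p\setminus\{q\}$, smooth in $\tau\in[\frac12,2]$. They are conformally equivalent to Hitchin's metric, and for $|y|\geq R_0$ they satisfy
\begin{equation}\label{af}
g_{a,\tau}=g_E+k_{a,\tau},\qquad k_{a,\tau}=\tau k_{w_a}+O(|y|^{-3}).
\end{equation}
This expansion may be differentiated in $y$ and $\tau$.

\subsection{The approximate solutions}
There are three parameters, chosen in this order: a small $\sigma$, a much smaller $\ep$, and a large $\lambda$ with $\lambda^{-2}\leq\sigma\ep^2$. Put $t=\ep^2$. Constants $C$ are independent of all three.

Fix any orbifold-cone metric $g$ on $(M,\Sigma)$ with cone angle $2\pi/p$. With respect to $\lambda^2g$, let $\{x_j\}$ be a maximal $10$-separated subset of the set of points at distance at least $10p$ from $\Sigma$. For large $\lambda$, every point is within distance $10p+11$ of some $x_j$, and the balls $B_3(x_j)$ are disjoint and nearly Euclidean. Cutting off in normal coordinates gives a metric $g_\lambda$ which is Euclidean on each $B_2(x_j)$. Its curvature is $O(\lambda^{-2})$, with all derivatives. For $v=(v_j)\in\bigoplus_jE$, define
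\[
\Psi v=\sum_j\psi_{v_j}(\,\cdot-x_j).
\]

Suppose that $|v_j|\leq v_0$ for all $j$. We modify $B_2(x_j)$ as follows, placing $x_j$ at the origin. Fix distinct points $y_1,\dots,y_{60}$ in the unit ball, and let $r_a=|x-\sigma y_a|$. Let $\zeta(s)$ be a cutoff equal to $1$ for $s\leq\frac14$ and to $0$ for $s\geq\frac12$, and put $\zeta_a=\prod_{b\neq a}\zeta(\log r_b/\log\ep)$. Where all $r_a\geq\ep R_0$, define
\begin{equation}\label{gv}
g_v=g_E+\chi(x)\sum_a\zeta_a(x)\,k_{a,\tau_a(v_j)}\Big(\frac{x-\sigma y_a}{\ep}\Big).
\end{equation}
For $r_a\leq\ep^{1/2}$ this is the metric $\ep^2g_{a,\tau_a(v_j)}$. So it extends over a copy of $P_p$ attached at $\sigma y_a$. We call the modified ball the $j$th \emph{cell}. Outside the cells, put $g_v=g_\lambda$. This defines metrics $g_v$ on a fixed orbifold $X=(M,\Sigma)\#NP_p$.

Next we choose a weight $\rho$. It equals $1$ outside the balls $B_1(x_j)$. In each cell it is a fixed function of $|x|$ for $|x|\geq2\sigma$, equal to $|x|$ for $2\sigma\leq|x|\leq\frac12$. For $|x|\leq2\sigma$ it is $\sigma\rho_1(x/\sigma)$, where $\rho_1$ is fixed, equals $|y-y_a|$ near $y_a$, and equals $|y|$ for $|y|\geq\frac32$. On each copy of $P_p$ it is continued as $\ep\rho_2$, where $\rho_2$ is fixed and equals $|y|$ for $|y|\geq R_0$. The metrics
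\[
\hat g_v=\rho^{-2}g_v
\]
have bounded geometry. Each cell consists of a fixed number of bounded pieces joined by nearly cylindrical necks. A ball of radius $R$ meets at most $C(1+R)^4$ cells, so
\begin{equation}\label{growth}
\operatorname{Vol}(B_R)\leq C(1+R)^5 .
\end{equation}

\begin{lemma}\label{error}
We have $W^+(\hat g_v)=t\Psi v+e_v$, where $e_v$ and its first three derivatives are bounded by $C\sigma t$. The derivative of $e_v$ with respect to $v_j$ is supported in the $j$th cell and has $L^2$ norm at most $C\sigma t$.
\end{lemma}

\begin{proof}
All sizes are measured with $\hat g_v$. The estimates below also hold for derivatives, including those in $v_j$. Outside the cells, $W^+=O(\lambda^{-2})$. Where some $r_a\leq\ep^{1/2}$, and on the copies of $P_p$, we have $W^+=0$.

Suppose $\ep^{1/2}\leq r_a\leq\ep^{1/4}$. There $g_v$ is the sum of an anti-self-dual metric $g_E+O(\ep)$ and a term $\zeta(\log r_a/\log\ep)\,k'$. The tensor $k'$ and its Euclidean derivatives are bounded by $C_\sigma t$, where $C_\sigma$ depends on $\sigma$. Hence $|W^+|\leq C_\sigma t/|\log\ep|$.

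In the rest of the cell all $r_a\geq\ep^{1/4}$. The terms quadratic in $g_v-g_E$ are $O(\ep^3)$, and the remainders in \eqref{af} contribute $O(\ep^{9/4})$. What is left is
\[
t\rho^2\,\D_{g_E}\Big(\chi\sum_a\tau_a(v_j)\,k_{w_a}(x-\sigma y_a)\Big).
\]
This vanishes for $|x|\leq1$. For $|x|\geq1$ it equals $t\psi_{v_j}+O(\sigma t)$, by \eqref{balance}. Finally, a cell has volume $O(|\log\ep|)$. So for $\ep$ small depending on $\sigma$, the other errors are at most $\sigma t$, both pointwise and in $L^2$.
\end{proof}

\subsection{The linear estimate}
We give $\bigoplus_jE$ the $\ell^2$ norm.

\begin{lemma}\label{linear}
For the metrics $\hat g_v$ on $X$,
\begin{equation}\label{est}
\|U\|\leq C(\|\D^*U\|+\|\Psi^*U\|).
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{est} for $(M,g_\lambda)$. Let $B$ be a ball of radius $100p$ in a uniformizing chart. We claim that for large $\lambda$,
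\[
\|U\|^2_{L^2_1(B)}\leq C\Big(\|\nabla^2U\|^2_{L^2(B)}+\sum|(\Psi^*U)_j|^2\Big),
\]
where the sum is over the lifts of the points $x_j$ with $B_2(x_j)\subset B$. If not, a limit as $\lambda\to\infty$ gives a non-zero affine $E$-valued function on a Euclidean ball, for which all terms in the sum vanish. By \eqref{moment} and the evenness of $\psi_w$, this function vanishes at the limits of the points $x_j$. These points are too dense to lie in a hyperplane, which is a contradiction. Sum the claim over a cover of bounded multiplicity and use \eqref{ibp} with $\kappa=O(\lambda^{-2})$. This gives \eqref{est} for $g_\lambda$.

It follows that $\D\D^*+\Psi\Psi^*$ has a uniformly bounded inverse from $L^2$ to $L^2_4$. So any $U$ can be written as $\D h+\Psi b$, with $\|h\|_2+\|b\|\leq C\|U\|$. Apply Lemma \ref{puncture}(1) in each flat ball $B_1(x_j)$, where the constants are the same for all $j$ and $\D\K=0$. As in the proof of Lemma \ref{puncture}(2), we get \eqref{est} on $M\setminus\{x_j\}$, for the conformal metric with cylindrical ends at the $x_j$.

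By Lemma \ref{puncture}(2), two further models are coercive, uniformly in $\tau$. They are $\rho_1^{-2}g_E$ on $S^4\setminus\{y_1,\dots,y_{60},\infty\}$, and $\rho_2^{-2}g_{a,\tau}$ on $P_p\setminus\{q\}$. Choose a partition $\chi_1^2+\chi_2^2+\chi_3^2=1$ adapted to these three models, with transitions in the necks $\sigma^{2/3}\leq|x|\leq\sigma^{1/3}$ and $\ep^{3/4}\leq r_a\leq\ep^{1/2}$. Its derivatives are $O(1/|\log\sigma|)$. On each support, $\hat g_v$ differs from the model by at most $C_\sigma\ep^{1/2}$. Lemma \ref{patch} completes the proof.
\end{proof}

The error $e_v$ is small pointwise, but need not be small in $L^2(X)$. We therefore use the norms
\[
|f|_k=\sup_{x\in X}\|f\|_{L^2_k(B_1(x))},
\]
for which \eqref{quad} also holds.

\begin{lemma}\label{local}
The operator $\cL=\D\D^*+\Psi\Psi^*$ of $\hat g_v$ is invertible, and $|\cL^{-1}f|_7\leq C|f|_3$.
\end{lemma}

\begin{proof}
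We use exponential weights, as in \cite{CT}. By Lemma \ref{linear} and elliptic estimates, $\cL:L^2_7\to L^2_3$ has a uniformly bounded inverse. Let $d$ be a smoothing of the distance from a point, with bounded derivatives. The operator $\Psi\Psi^*$ is a sum of blocks with disjoint supports of bounded diameter. So $e^{-\alpha d}\cL e^{\alpha d}-\cL$ has norm $O(\alpha)$. For a small fixed $\alpha>0$ we obtain
\[
\|e^{-\alpha d}\cL^{-1}f\|_7\leq C\|e^{-\alpha d}f\|_3\leq C|f|_3,
\]
where the last step uses \eqref{growth}. Now vary the point.
\end{proof}

\subsection{Proof of Theorem \ref{split}}
By Lemmas \ref{error} and \ref{local} and the contraction principle, the equation
\[
\cL u=-e_v-\cN(\D^*u)
\]
has a solution $u_v$, continuous in $v$, with $|u_v|_7\leq C\sigma t$. For $h=\D^*u_v$, this equation says that
\[
\F_{\hat g_v}(h)=\Psi\big(tv-\Psi^*u_v\big).
\]
If $\sigma$ is small, then $v\mapsto t^{-1}\Psi^*u_v$ maps the product of the balls $\{|v_j|\leq v_0\}$ to itself. Brouwer's theorem gives a fixed point $v$. For this $v$, the metric $g'=(\hat g_v)^h$ is anti-self-dual, and it is smooth by elliptic regularity.

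It remains to show that $g'$ is unobstructed. Let $w\in E$ be a unit vector, and let $\dot g$ be the trace-free part of the derivative of $\hat g_v$ with respect to $v_j$ in the direction $w$. It is supported in the $j$th cell. By \eqref{gv} it decays exponentially along the necks, up to terms of size $C_\sigma t$, so $\|\dot g\|_2\leq C$. Where $W^+(\hat g_v)\neq0$, the derivative of $\hat g_v$ is $O(\ep)$. Differentiating the identity in Lemma \ref{error}, and using $\|h\|_{C^2}\leq C\sigma t$, we find
\[
\|\D_{g'}\dot g-t\psi_w(\,\cdot-x_j)\|\leq C\sigma t .
\]
Suppose $\D_{g'}^*U=0$. Pairing with $U$ shows that $|(\Psi^*U)_j|$ is at most $C\sigma$ times the $L^2$ norm of $U$ on the $j$th cell. Hence $\|\Psi^*U\|\leq C\sigma\|U\|$. The estimate \eqref{est} holds for $g'$ as well, by \eqref{garding}. For small $\sigma$ it gives $U=0$. \qed

\section{Surgery along arcs}\label{chains}

From now on $p=2$. Put $r=|x'|$. On the complement of the axis, $r^{-2}g_E$ is the product metric on $\Hy\times S^2$, where $\Hy$ is the upper half-plane with coordinates $(x_0,r)$.

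\subsection{The model}
Fix $L>0$ and an integer $n\geq5$ with $n+1$ divisible by $3$. Put $\eta=L/(\sqrt2(n-1))$. Let $\Pi\subset\Hy$ be the part of the strip $0\leq x_0\leq L$ outside the $n$ half-discs of radius $\eta$ centered at
\[
x_0=\sqrt2\,\eta\,(i-1),\qquad i=1,\dots,n .
\]
This is a right-angled hyperbolic polygon with one ideal vertex. Its sides, in order, are the vertical side $e_0$, the circular sides $e_1,\dots,e_n$, and the vertical side $e_{n+1}$.

Let $\iota_i$ be the reflection of $\Hy$ in $e_i$. Let $s_i\in O(3)$ change the sign of the coordinate $x_j$, where $j\in\{1,2,3\}$ and $j\equiv i\pmod 3$. The $s_i$ commute, so $\iota_i\mapsto s_i$ defines a homomorphism $s$ from the reflection group of $\Pi$ to $O(3)$. Its graph $\Gamma$ acts on $\Hy\times S^2$ preserving orientation. Define
\[
Y_n=(\Hy\times S^2)/\Gamma .
\]
This orbifold is complete and locally conformally flat. Its singular set has cone angle $\pi$, and consists of the products of the sides $e_i$ with the great circles fixed by $s_i$. There are two nodes over each of the $n+1$ finite vertices of $\Pi$. The part $\{r>\eta\}$ is the quotient of $\{|x'|>\eta\}\subset\RR^4$ by $G_L$. The parts $\{r\leq L\}$ have bounded geometry, uniformly in $n$.

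\begin{proposition}\label{chain}
The orbifolds $Y_n$ are $C$-coercive, with $C$ independent of $n$ and $L$.
\end{proposition}

The proof compares $\D^*$ with the de Rham complex of a flat bundle. It is a quantitative form of the Eastwood--Singer argument for conformally flat manifolds, presented in \cite[Section 8]{LeBrun}.

The Lie algebra of conformal vector fields is
\begin{equation}\label{lie}
\mathfrak g=\Lambda^2(\RR^{2,1}\oplus\RR^3)=\so(2,1)\oplus(\RR^{2,1}\otimes\RR^3)\oplus\so(3).
\end{equation}
Let $\mathcal A$ be the associated flat bundle over $Y_n$. View $\Hy$ as a hyperboloid in $\RR^{2,1}$. A point $\nu\in\Hy$ determines a positive definite inner product on $\RR^{2,1}$, by changing the sign along $\nu$. This gives a metric on $\mathcal A$ which is constant along $S^2$.

\begin{lemma}\label{gap}
For compactly supported $\mathcal A$-valued two-forms $\alpha$ on $Y_n$,
\[
\|\alpha\|^2\leq C(\|d\alpha\|^2+\|d^*\alpha\|^2),
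\]
with $C$ independent of $n$ and $L$.
\end{lemma}

\begin{proof}
The Laplacian is the sum of the commuting non-negative Laplacians of the two factors. That of $S^2$ is at least $2$ on the orthogonal complement of its kernel. So we may assume that $\alpha$ is $f\,\mathrm{vol}_{S^2}$ or $f\,\mathrm{vol}_{\Hy}$, where $f:\Hy\to\mathfrak g$ is equivariant up to the sign $\det s$. The Hodge star of $\Hy$, combined with the Cartan involution at $\nu$, reduces the second case to the first. It remains to show that $\|f\|\leq C\|df\|$, and we treat the summands of \eqref{lie} separately.

The first two summands are copies of $\RR^{2,1}$, tensored with orthogonal representations. For these we use a computation of Matsushima--Murakami type \cite{MM}. Write $f=a\nu+b$, with $b$ tangent to $\Hy$. Then $df=(da+b^\flat)\nu+(\nabla b+a\,\mathrm{Id})$, so
\[
|df|^2=|da|^2+|\nabla b|^2+2|a|^2+|b|^2+2\operatorname{div}(ab).
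\]
Integrating gives $\|f\|\leq\|df\|$.

In the last summand, $\so(3)\otimes\det\cong\RR^3$. So $f$ is a map to $\RR^3$ with $f\circ\iota_i=s_if$. Each component of $f$ therefore vanishes on every third side of $\Pi$. Cover $\Pi\cap\{r\leq2\eta\}$ by the regions lying above three consecutive circular sides. These regions are connected, overlap boundedly, and have only finitely many isometry types. Poincar\'e's inequality bounds the $L^2$ norm of $f$ on their union by $C\|df\|$. On the rest of $\Pi$, whose area form is $r^{-2}dx_0\,dr$, integrate Hardy's inequality
\[
\int_{2\eta}^\infty\frac{|f|^2}{r^2}\,dr\leq C\int_\eta^\infty|\partial_rf|^2\,dr+C\int_\eta^{2\eta}\frac{|f|^2}{r^2}\,dr
\]
with respect to $x_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chain}]
We use the conformally invariant splitting operator described in \cite[Section 2]{GG}. It associates to a section $U$ of $S^2_0\Lambda^2_+$ a self-dual two-form $z$ with values in $\mathcal A^*$. We identify $\mathcal A^*$ with $\mathcal A$ by the Killing form $B$. In flat coordinates, the value of $z$ on a conformal vector field $\xi$ is
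\[
z_{ab}(\xi)=U_{abcd}\,\partial_c\xi_d-2\,\xi_d\,\partial_cU_{abcd}.
\]
The algebraic symmetries of $U$ give $\partial_az_{ab}(\xi)=-2\xi_d\,\partial_a\partial_cU_{abcd}$. So $dz$ is an algebraic linear function of $\D^*U$. At any point, $z$ annihilates the dilation and the special conformal vector fields centered there, and on the rotations it is given by $U$. Hence $B(z\wedge z)$ is a non-zero constant times $|U|^2\,dV$. All of these objects are invariant under a transitive isometry group of $\Hy\times S^2$. Therefore
\[
|z|\leq C(|U|+|\nabla U|),\qquad |dz|\leq C|\D^*U|,
\]
with universal constants, and $B$ is bounded.

Let $U$ have compact support. By Lemma \ref{gap} and completeness, we can solve $\Delta\beta=z$ with $\|d\beta\|+\|d^*\beta\|\leq C\|z\|$. The decomposition $z=dd^*\beta+d^*d\beta$ is orthogonal, so
\[
\|d^*d\beta\|^2=\langle d\beta,dz\rangle\leq C\|z\|\,\|dz\| .
\]
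The form $B$ is parallel. Substituting the decomposition for one factor of $z$, and using Stokes's theorem, we get
\[
\|U\|^2\leq C\Big|\int B(z\wedge z)\Big|\leq C\|dz\|\,\|z\|+C\|dz\|^{1/2}\|z\|^{3/2}.
\]
By \eqref{garding}, which requires only curvature bounds, it follows that
\[
\|U\|^2\leq C\|\D^*U\|^{1/2}\big(\|U\|+\|\D^*U\|\big)^{3/2}.
\]
This implies $\|U\|\leq C\|\D^*U\|$.
\end{proof}

\begin{remark}
Two alternating reflections of $S^2$ would give an orbifold with the same local groups. But one component of $f$ in the proof of Lemma \ref{gap} would then satisfy no vanishing condition, and the lemma would fail. This is why we use three.
\end{remark}

\subsection{Inserting the model}
Let $A$ be a straight arc of length $L$ in an orbifold $X$. For small $\mu$ and $\eta<\mu$, let $X_{A,n}$ be obtained by replacing the neighborhood $\{r\leq\mu\}$ of $A$ by the part $\{r\leq\mu\}$ of $Y_n$.

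\begin{proposition}\label{insert}
If $(X,g)$ is compact, anti-self-dual and unobstructed, then $X_{A,n}$ admits an unobstructed anti-self-dual metric for all large $n$ with $3\mid n+1$.
\end{proposition}

\begin{proof}
Let $\rho$ be as in Lemma \ref{puncture}, so that $\rho=r$ near $A$. There, replace $g$ by $g_E+(1-\chi(r/\mu))(g-g_E)$. Since $g-g_E=O(r)$, this changes $\rho^{-2}g$ by $O(\mu)$, with all derivatives. The new metric is that of $\Hy\times S^2$ for $r\leq\mu$. So for $\eta\leq\mu^3$ it extends by the metric of $Y_n$ to a metric $\hat g$ on $X_{A,n}$, of bounded geometry.

The tensor $W^+(\hat g)$ is $O(\mu)$ with all derivatives. It is supported in $\{\mu\leq r\leq2\mu\}$, which has volume $O(\mu^{-1})$. Thus
\[
\|W^+(\hat g)\|_3=O(\mu^{1/2}).
\]
Choose a partition of unity depending on $\log r$, with its transition in $\mu^2\leq r\leq\mu$. By Lemma \ref{puncture}(2), Proposition \ref{chain} and Lemma \ref{patch}, the metrics $\hat g$ are uniformly coercive as $\mu\to0$. Lemma \ref{ift} now applies.
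\end{proof}

\section{Joining the components}\label{join}

Write $P=P_2$, so that $P\cong\CPb/c$. The sum $X\nat P$ replaces the singular set $\Sigma$ by $\Sigma\#\RP^2_+$. As $\RP^2$ is non-orientable, it depends only on the component of $\Sigma$ at which it is formed. Let $S=S^4/\langle c\rangle$ and $F=S^4/\Gamma_0$, where $S^4=\CC^2\cup\{\infty\}$. The singular set of $S$ is an unknotted sphere. That of $F$ consists of two spheres crossing at two nodes.

\subsection{The topology of the surgery}

\begin{lemma}\label{top}
Let $X=X_1\#P$, with a chosen component of the singular set of $X_1$, which has cone angle $\pi$. For any orbifold metric on $X$, there is a straight arc $A$ such that
\[
X_{A,n}\cong X_1\nat F\nat\cdots\nat F\nat P,
\]
with $n+1$ copies of $F$. The first sum is formed at the chosen component.
\end{lemma}

\begin{proof}
Let $Q$ be a disc with corners. Label each side either as \emph{free} or by one of the reflections $s_i$, with adjacent sides labelled differently. Form an orbifold $O(Q)$ from $Q\times S^2$ by collapsing $S^2$ to a point over the free sides, and dividing by $s_i$ over a side labelled $s_i$. A bigon with one free side gives $S$, and a triangle with one free side gives $F$. An arc in $Q$ between two free sides lifts to $S^3$, and exhibits $O(Q)$ as a sum $\#$. An arc from a free side to a side labelled $s_i$ lifts to $S^3/\langle c\rangle$, and exhibits it as a sum $\natural$.

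In particular $S\#S=O(Q_0)$, where $Q_0$ is a quadrilateral with sides labelled $s_3$, free, $s_3$, free. Since $S$ is a unit for $\natural$,
\[
X\cong X_1\nat O(Q_0)\nat P .
\]
Let $A$ be one of the free sides of $Q_0$, with the two sums formed away from it. A neighborhood of $A$ has the form $(\RR\times B^3)/G_L$. Reparametrize the axis by arclength, project the coordinate normal vectors to the normal bundle, and orthonormalize them by polar decomposition. These changes are equivariant and can be made by an isotopy. They make $A$ straight.

The surgery replaces this free side by $n$ sides labelled $s_1,\dots,s_n$. The new polygon has the sides $e_0,\dots,e_{n+1}$ and one free side. Disjoint arcs from the free side to $e_1,\dots,e_n$ split its orbifold into $n+1$ summands. Each contains one vertex $e_i\cap e_{i+1}$, and is a copy of $F$.
\end{proof}

\subsection{Resolving the nodes}
The Eguchi--Hanson metric on the minimal resolution of $\CC^2/\{\pm1\}$ is Ricci-flat and anti-self-dual. It is invariant under ${\rm U}(2)$ and under $c$. Adding a point at infinity gives a smooth compact conformal orbifold \cite{LS,KS}. Let $Z$ be its quotient by $c$. This orbifold has exactly one node, and cone angle $\pi$ along the rest of its singular set.

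The orbifold $Z$ is unobstructed. Indeed, by \eqref{conf}, an element of $\ker\D^*$ gives a solution $U=O(|x|^{-4})$ of $\D^*U=0$ on the Eguchi--Hanson space, with corresponding decay of derivatives. By \eqref{itoh} and two integrations by parts, $U$ is parallel, and so $U=0$. To \emph{resolve} a node means to take the connected sum with $Z$ at that node. By Proposition \ref{sum}, this preserves the existence of an unobstructed anti-self-dual metric.

\begin{lemma}\label{resolve}
The two nodes of $F$ can be resolved so that the result is $P\nat P$.
\end{lemma}

\begin{proof}
Use the oriented complex coordinates $(z_1,z_2)$ at $0$ and $(z_1,\bar z_2)/|z|^2$ at $\infty$. In both, $c$ is complex conjugation. The resolved orbifold is $V/c$, where $V$ is obtained from $S^4/\{\pm1\}$ by taking minimal resolutions at these two points. The manifold $V$ has negative definite intersection form.

The torus $T=\RR^2/(\ZZ^2+\ZZ(\frac12,\frac12))$ acts on $V$ with a quadrilateral as orbit space. We may write $V$ as a quotient of the product of this quadrilateral with $T$, so that $c$ acts by inversion on $T$. The circles collapsed over the four sides are generated, in order, by
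\[
(1,0),\qquad(\tfrac12,\tfrac12),\qquad(0,1),\qquad(-\tfrac12,\tfrac12).
\]
The second and fourth vectors form a basis of the lattice. So, as in Orlik--Raymond \cite{OR}, an arc joining these two sides lifts to a three-sphere on which $T$ and $c$ act in the standard way. It splits $V$ as an equivariant connected sum of two manifolds whose orbit spaces are triangles. Each is a complex projective plane on which $c$ is conjugation. Each has the orientation of $\CPb$, because $V$ is negative definite. Dividing by $c$ gives $P\nat P$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $X_0$ be the orbifold $(M,\Sigma)$ with cone angle $\pi$. Form all sums $\natural$ along the chosen component of $\Sigma$. Call $(m,k)$ \emph{admissible} if
\[
(X_0\nat mP)\#kP
\]
admits an unobstructed anti-self-dual metric. By Theorem \ref{split}, some pair $(0,k)$ is admissible.

Suppose $(m,k)$ is admissible with $k\geq1$. Write the orbifold as $X_1\#P$, and choose an arc by Lemma \ref{top}. By Proposition \ref{insert}, for some $n$ there is an unobstructed anti-self-dual metric on $X_1\nat F\nat\cdots\nat F\nat P$, with $n+1$ copies of $F$. Resolve its nodes one at a time. By Lemma \ref{resolve}, each $F$ becomes $P\nat P$, whose singular set is connected. The resulting orbifold is therefore $X_1\nat(2n+3)P$. So $(m+2n+3,k-1)$ is admissible.

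After finitely many steps we reach an admissible pair $(N_0,0)$. By Proposition \ref{sum}, $(N,0)$ is admissible for every $N\geq N_0$. The orbifold $X_0\nat NP$ is the pair $(M,\Sigma\#N\RP^2_+)$ with cone angle $\pi$. \qed

\section{Proofs of Corollaries}\label{coro}

\begin{proof}[Proof of Corollary \ref{c1}]
For the first statement, apply Theorem \ref{split} with $\Sigma$ empty. For the second, apply Theorem \ref{main} to an unknotted two-sphere in a ball.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
We use the preceding results with orientations reversed, so that Hitchin's metrics are self-dual with singular set $\RP^2_-$. For (1), apply Proposition \ref{sum} to $j$ copies of Hitchin's orbifold, joined at singular points. Part (3) is Theorem \ref{main}.

For (2), apply (3) to $\Sigma=\RP^2_+$. This gives an unobstructed self-dual metric with cone angle $\pi$ along a surface $\Sigma^{j_0}$, where $j_0=N+1$ and $[\Sigma^{j_0}]^2=-2j_0+4$. Join $m$ copies of this orbifold and $j-mj_0$ copies of Hitchin's orbifold at singular points, using Proposition \ref{sum}. The singular set is a surface $\Sigma^j\subset S^4$ with self-intersection $-2j+4m$.
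\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
The quotient $\tilde M/\iota$ is an oriented four-manifold, and the fixed set maps to a surface $\Sigma$ in it. Apply Theorem \ref{main} to this pair. The orbifold $(\tilde M/\iota)\nat NP$ is the quotient of $(\tilde M,\iota)\#N(\CPb,c)$, so its metric lifts to a smooth invariant anti-self-dual metric.

For the last statement, let $\tilde M$ be the double cover of $M$ branched along an unknotted two-sphere in a ball. The resulting anti-self-dual manifold is $M\#M\#N\CPb$. Its involution has connected fixed set, and the quotient is $M$.
\end{proof}

\end{document}
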